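\documentclass[11pt,leqno,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ct}{\mathbin{\lrcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}

\begin{document}

\begin{center}
{\LARGE\bf One-sided and tolerant testing of quantum states,
and derivatives of polynomials

}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{4mm}

\noindent
{\small{\bf Abstract.}
Let $R$ be a set of pure quantum states, and let $F_R(\rho)$ be the largest
fidelity of a state $\rho$ with a member of $R$.
We prove that if $R$ can be tested with one-sided error from a number of copies
independent of the dimension, then $F_R(\rho)$ can be estimated to any accuracy,
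for any mixed state $\rho$, from a number of copies independent of the dimension.

One-sided testability is also equivalent to the uniform convergence of
$(\tr\Pi_t\rho^{\otimes t})^{1/t}$ to $F_R(\rho)$, where $\Pi_t$ projects onto the span
of the $t$-th tensor powers of the members of $R$.
The main tool is a regularity lemma for the derivatives of a homogeneous polynomial.

It follows that stabilizer fidelity and product state fidelity can be estimated
within $\Delta$ from $(1/\Delta)^{O(1)}$ copies, whatever the number of qubits or parties.
So both classes have fully tolerant tests.
The same holds for the states of stabilizer rank at most $k$, for each fixed $k$.

}

\section{Equivalence of one-sided testability, tolerant testability, and uniform convergence}

Stabilizer states \cite{GNW} and product states \cite{HM} can be tested with a number of
copies that is independent of the size of the system.
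These tests, and the tolerant tests of \cite{AD,BDH,GIKL,MT}, leave open whether such a
number of copies can separate fidelity $\geq a$ from fidelity $\leq a'$ for \emph{all}
$a'<a$.
We show that it can, and that this is so for every class of pure states with a one-sided test.
For properties of dense graphs, the passage from testing to estimation is due to
Fischer and Newman \cite{FN}; for properties of strings it fails \cite{FF}.

The form of Theorem \ref{T1} follows Schrijver \cite{Sch}.
He studies the seminorm $\sup_{r\in R}|\ip{r}{x}|$ defined by a subset $R$ of a Hilbert
space, and shows that a very weak dimension-free hypothesis on $R$ improves itself to a very
strong one.
The improvement starts from an increment argument: a direction with large correlation
is used to make progress, and progress is bounded.
Applied to a homogeneous polynomial, this isolates a few variables, and leaves
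coefficients that are small in all other directions.
For pure states, $F_R$ is the square of Schrijver's seminorm.
Lemma \ref{L1} resembles his concentration phenomenon, but works at an exponentially small
scale, with explicit bounds and without a group.

Let $H$ be a finite-dimensional complex Hilbert space, with inner product antilinear in the
first argument.
We write $x^t$ for $x^{\otimes t}$, and $\dist$ for distance in norm.
A \emph{class} in $H$ is a nonempty closed set $R$ of unit vectors that is invariant under
multiplication by scalars of modulus 1.
For a density operator $\rho$ on $H$ (a \emph{state}), define
\begin{equation}
F_R(\rho):=\max_{\varphi\in R}\ip{\varphi}{\rho\varphi}.
\end{equation}
A unit vector $v$ is identified with the corresponding pure state. Then
\begin{equation}\label{distF}
\dist(v,R)^2=2-2\sqrt{F_R(v)}\leq 2(1-F_R(v)).
\end{equation}
An \emph{$N$-copy test} is an operator $M$ on $H^{\otimes N}$ with $0\leq M\leq I$.
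It accepts $\rho$ with probability $\tr M\rho^{\otimes N}$, and rejects otherwise.
It is \emph{complete} for $R$ if it accepts each member of $R$ with probability 1.
Let $W_t=W_t(R)$ be the span of $\{\varphi^t\mid\varphi\in R\}$, and let $\Pi_t$ be the
orthogonal projection onto $W_t$.

\begin{theorem}\label{T1}
Let $\mathcal R$ be a family of classes, in spaces of arbitrary finite dimensions.
Then {\rm (i)}, {\rm (ii)} and {\rm (iii)} are equivalent.

\smallskip\noindent
{\rm (i)} $\mathcal R$ is \textbf{one-sidedly testable}:
for each $\gamma>0$ there are $m$ and $\delta>0$ such that each $R\in\mathcal R$ has a
complete $m$-copy test that rejects each unit vector $v$ with $\dist(v,R)>\gamma$
with probability more than $\delta^2$.

\smallskip\noindent
{\rm (ii)} $(\tr\Pi_t\rho^{\otimes t})^{1/t}$ tends to $F_R(\rho)$ as $t\to\infty$,
uniformly over all $R\in\mathcal R$ and all states $\rho$.

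\smallskip\noindent
{\rm (iii)} $\mathcal R$ is \textbf{fully tolerantly testable}:
for all $0\leq a'<a\leq 1$ there is an $N$ such that each $R\in\mathcal R$ has a
complete $N$-copy test that accepts each state $\rho$ with probability
at least $2/3$ if $F_R(\rho)\geq a$, and at most $1/3$ if $F_R(\rho)\leq a'$.
\end{theorem}

To state the bounds, call $R$ \emph{$(m,\gamma,\delta)$-sound} if each unit vector $v$ with
$\dist(v^m,W_m)\leq\delta$ satisfies $\dist(v,R)\leq\gamma$.
If $M$ is a complete $m$-copy test, then $I-M$ vanishes on $W_m$, so $I-M\leq I-\Pi_m$.
Therefore
\begin{equation}\label{rej}
\text{$M$ rejects $v$ with probability at most $\dist(v^m,W_m)^2$.}
\end{equation}
So the test in (i) makes $R$ $(m,\gamma,\delta)$-sound.
Soundness persists if we decrease $\delta$, or increase $m$
(as $W_{m+1}\subseteq W_m\otimes H$).

\begin{theorem}\label{T2}
Let $a,\eps\in(0,1]$ and $\gamma:=\eps\sqrt a/64$.
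Let $R$ be $(m,\gamma,\delta)$-sound, with $m\geq2$ and $0<\delta\leq\gamma$.
Then $R$ has a complete test on
\begin{equation}
O\bigl(m^2(16/a)^{m+2}\ln(2/a)\,\eps^{-3}\delta^{-2}\bigr)
\end{equation}
copies that accepts $\rho$ with probability at least $2/3$ if $F_R(\rho)\geq a$,
and at most $1/3$ if $F_R(\rho)\leq(1-\eps)a$.
The implied constant is absolute.
\end{theorem}

Both theorems follow from three lemmas.
For a symmetric tensor $\Phi\in H^{\otimes t}$ and any $\Omega\in H^{\otimes j}$ with
$j\leq t$, define the contraction $\Omega\ct\Phi\in H^{\otimes(t-j)}$ by
$\ip{Y}{\Omega\ct\Phi}=\ip{\Omega\otimes Y}{\Phi}$ for all $Y$.
It is a symmetric tensor, antilinear in $\Omega$, of norm at most $\|\Omega\|\|\Phi\|$.
Put
\begin{equation}
D_m(\Phi):=\{\Omega\ct\Phi\mid\Omega\in H^{\otimes(t-m)}\}.
\end{equation}
If $\Phi$ is viewed as a homogeneous polynomial of degree $t$, then $D_m(\Phi)$ is the span
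of its partial derivatives of order $t-m$.
The first lemma says that if a polynomial is not too small at $\psi$, then this span nearly
contains the $m$-th power of a linear form that correlates with $\psi$.%
\footnote{Contracting with a high power of one vector is a form of reweighting, as used by
Barak, Kothari and Steurer \cite{BKS} to round sum-of-squares relaxations.
Their bounds depend on $\dim H$, as do those in the quantum de Finetti theorem \cite{CKMR}.}

\begin{lemma}\label{L1}
Let $a,\delta\in(0,1]$, $0<\eps\leq1/2$, $m\geq1$, and
\begin{equation}\label{tbound}
t\geq 120\,(4/a)^{m+1}\ln(6/a)\,(\eps\delta)^{-2}.
\end{equation}
Let $\Phi\in H^{\otimes t}$ be symmetric and let $\psi\in H$, with $\|\Phi\|=\|\psi\|=1$ and
$|\ip{\psi^t}{\Phi}|^2\geq a^t$.
Then there is a unit vector $v\in H$ with
\begin{equation}
|\ip{\psi}{v}|\geq(1-2\eps)\sqrt a
\quad\text{and}\quad
\dist(v^m,D_m(\Phi))\leq\delta.
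\end{equation}
\end{lemma}

\begin{proof}
Set $b:=(1-\eps)a$, $\eta:=\eps b$, $\ell:=\ln(6/a)$, and
$r:=\lfloor\eps t/(2\ell)\rfloor$.
Then $b\geq a/2$, $\eta\leq1/2$, and $\eta+\ln(1/b)\leq\ell$.
By (\ref{tbound}), $r\geq m$ and $r\geq\eps t/(4\ell)$.

\medskip\noindent
\emph{The potential.}
For $w\in H$ and $k\in\{0,\ldots,t-r\}$, define
\begin{equation}
Q(w,k):=b^{-k}\,e^{-k\|w-\psi\|^2/\eta}\,\|w^k\ct\Phi\|^2.
\end{equation}
We go directly to the point where no increment is possible:
choose $(w,k)$ maximizing $Q$.
The maximum exists, since $Q(\cdot,0)=1$, and $Q(\cdot,k)$ vanishes at infinity for $k\geq1$.
We have
\begin{equation}
Q(w,k)\geq Q(\psi,t-r)\geq(a/b)^tb^r\geq e^{\eps t-r\ell}\geq e^{\eps t/2}.
\end{equation}
With $d:=\|w-\psi\|$ we have $\|w\|^2e^{-d^2/\eta}\leq e^{2d-d^2/\eta}\leq e^{\eta}$,
and so $Q(w,k)\leq e^{k\ell}$.
Hence $k\geq r$.
Also $n:=t-k\geq r$.

For $i=0,\ldots,m$, define the symmetric tensors
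\begin{equation}
\chi_i:=\frac{w^{k-i}\ct\Phi}{\|w^k\ct\Phi\|}\in H^{\otimes(n+i)},
\qquad
\Theta_i:=\chi_0\ct\chi_i\in H^{\otimes i},
\end{equation}
and let $u:=\Theta_1\in H$.
Then $\|\chi_0\|=1$, $\Theta_0=1$, and $\Theta_m\in D_m(\Phi)$.
For $i\geq1$ we have $w\ct\chi_i=\chi_{i-1}$, and hence $w\ct\Theta_i=\Theta_{i-1}$.
In particular $\ip{w}{u}=1$.
The inequality $Q(w,k-i)\leq Q(w,k)$ gives
\begin{equation}\label{chi}
\|\chi_i\|^2\leq b^{-i}\quad(0\leq i\leq m),
\qquad\text{and so}\qquad\|u\|^2\leq1/b.
\end{equation}
We show that $v:=u/\|u\|$ has the required properties.

\medskip\noindent
\emph{Correlation with $\psi$.}
Fix $h\in H$ and put $y:=h\ct\chi_1$, so that $\ip{\chi_0}{y}=\ip{h}{u}$.
For small $z\in\C$, the tensor $(w+zh)^k\ct\Phi$, divided by $\|w^k\ct\Phi\|$, equals
$\chi_0+k\bar zy+\bar z^2Y+O(|z|^3)$ for some $Y$.
Therefore, for some $c\in\C$,
\begin{equation}
\begin{split}
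\ln\frac{Q(w+zh,k)}{Q(w,k)}
={}&2k\RE\bigl(\bar z\,\ip{h}{u-(w-\psi)/\eta}\bigr)+\RE(c\bar z^2)\\
&+|z|^2\bigl(k^2\|y\|^2-k^2|\ip{h}{u}|^2-k\|h\|^2/\eta\bigr)+O(|z|^3).
\end{split}
\end{equation}
The left side is never positive.
So the linear term vanishes, and, by averaging over the argument of $z$, the coefficient
of $|z|^2$ is not positive.
As $h$ is arbitrary,
\begin{equation}\label{opt}
w=\psi+\eta u,
\qquad
\|h\ct\chi_1\|^2-|\ip{h}{u}|^2\leq\frac{\|h\|^2}{\eta k}\quad\text{for all }h\in H.
\end{equation}
Since $\ip{w}{u}=1$, we obtain $\ip{\psi}{u}=1-\eta\|u\|^2\geq1-\eps$.
With (\ref{chi}) this gives
\begin{equation}
|\ip{\psi}{v}|\geq(1-\eps)\sqrt b\geq(1-2\eps)\sqrt a.
\end{equation}
It also gives $\|w\|^2=1+2\eta-\eta^2\|u\|^2\leq2$, and hence
$1/\|u\|\leq\|w\|\leq\sqrt2$.

\medskip\noindent
\emph{All other directions are small.}
For $h\in H$, let $h^\circ:=h-\ip{u}{h}w$.
The map $h\mapsto h^\circ$ is linear, and
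$\|h^\circ\|^2\leq(1+\sqrt{2/b})^2\|h\|^2\leq6\|h\|^2/b$.
The tensor $h^\circ\ct\chi_1=h\ct\chi_1-\ip{h}{u}\chi_0$ is the component of
$h\ct\chi_1$ orthogonal to $\chi_0$.
So its squared norm is the left side of the inequality in (\ref{opt}).
As $h^\circ\ct\chi_0=w\ct(h^\circ\ct\chi_1)$, we find
\begin{equation}\label{flat}
\|h^\circ\ct\chi_0\|^2\leq\frac{2\|h\|^2}{\eta k}.
\end{equation}
Let $P$ be the orthogonal projection of $H^{\otimes(n+1)}$ onto its symmetric tensors.
For each $x\in H$ one has%
\footnote{As $\chi_0$ is symmetric, $P$ acts on $x\otimes\chi_0$ as the average of the
identity and the $n$ transpositions that move the first factor.
Each such transposition $\tau$ satisfies
$\ip{x\otimes\chi_0}{\tau(x\otimes\chi_0)}=\|x\ct\chi_0\|^2$.}
\begin{equation}
\|P(x\otimes\chi_0)\|^2=\frac{\|x\|^2+n\|x\ct\chi_0\|^2}{n+1}.
\end{equation}
Hence, by (\ref{flat}) and $k,n\geq r$, the linear map
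$B:h\mapsto P(h^\circ\otimes\chi_0)$ has operator norm satisfying
\begin{equation}\label{Bnorm}
\|B\|^2\leq\frac{6}{br}+\frac{2}{\eta r}\leq\frac{5}{\eta r}.
\end{equation}

\medskip\noindent
\emph{$\Theta_m$ is close to $u^m$.}
Let $1\leq i\leq m$, $E\in H^{\otimes(i-1)}$, and $h\in H$.
As $w\ct\Theta_i=\Theta_{i-1}$, and as $\chi_i$ is symmetric,
\begin{equation}
\begin{split}
\ip{E\otimes h}{\Theta_i-\Theta_{i-1}\otimes u}
&=\ip{E\otimes h^\circ}{\Theta_i}\\
&=\ip{E\otimes h^\circ\otimes\chi_0}{\chi_i}
=\ip{E\otimes Bh}{\chi_i}.
\end{split}
\end{equation}
So $\Theta_i-\Theta_{i-1}\otimes u=(I\otimes B)^*\chi_i$, which by (\ref{chi}) has norm
at most $\|B\|b^{-i/2}$.
Now $\Theta_m-u^m=\sum_{i=1}^m(\Theta_i-\Theta_{i-1}\otimes u)\otimes u^{m-i}$.
Dividing by $\|u\|^m$, and using $1/\|u\|\leq\sqrt2$, we get
\begin{equation}
\dist(v^m,D_m(\Phi))\leq\|B\|\sum_{i=1}^m(2/b)^{i/2}
\leq\sqrt{12}\,\|B\|\,(2/b)^{m/2}.
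\end{equation}
By (\ref{Bnorm}), the square of the right side is at most
\begin{equation}
\frac{30(2/b)^{m+1}}{\eps r}\leq\frac{120\,\ell\,(4/a)^{m+1}}{\eps^2t}\leq\delta^2.
\end{equation}
This proves the lemma.
\end{proof}

The span $W_t$ is closed under taking derivatives, in the sense that these lie in $W_m$.
This turns Lemma \ref{L1} into an inverse theorem.

\begin{lemma}\label{L2}
Let $0<a\leq1$ and $0<\eps\leq1/8$.
Let $R$ be $(m,\gamma,\delta)$-sound, with $m\geq2$ and $0<\delta\leq\gamma\leq\eps\sqrt a$.
Let
\begin{equation}\label{tbound2}
t\geq120\,(2m+1)^2(4/a)^{m+1}\ln(6/a)\,(\eps\delta)^{-2}.
\end{equation}
Then each state $\rho$ with $\tr\Pi_t\rho^{\otimes t}\geq a^t$ satisfies
$F_R(\rho)\geq(1-8\eps)a$.
\end{lemma}

\begin{proof}
Let $\psi\in H\otimes H'$ be a purification of $\rho$.
Let $\Phi$ be $(\Pi_t\otimes I)\psi^t$, scaled to norm 1, where $\Pi_t$ acts on the $t$
factors $H$.
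As $\Pi_t$ commutes with all permutations of the factors, $\Phi$ is a symmetric tensor over
$H\otimes H'$.
Moreover, $|\ip{\psi^t}{\Phi}|^2=\tr\Pi_t\rho^{\otimes t}\geq a^t$.
Since $W_t\subseteq W_m\otimes H^{\otimes(t-m)}$, the space $D_m(\Phi)$ is contained in
$U:=W_m\otimes H'^{\otimes m}$.

Apply Lemma \ref{L1} with $\delta':=\delta/(2m+1)$.
It gives a unit vector $v\in H\otimes H'$ with $|\ip{\psi}{v}|\geq(1-2\eps)\sqrt a$ and
$\dist(v^m,U)\leq\delta'$.

Let $\nu$ be the reduced state of $v$ on $H$, and let $S$ interchange the first two
factors $H$.
The projection $(I-S)/2$ vanishes on $U$, so
\begin{equation}
\tfrac12(1-\tr\nu^2)=\|\tfrac12(I-S)v^m\|^2\leq\delta'^2.
\end{equation}
Hence the largest eigenvalue of $\nu$ is at least $1-2\delta'^2$.
By the Schmidt decomposition, there are unit vectors $x\in H$ and $x'\in H'$ with
$\|v-x\otimes x'\|\leq2\delta'$.
Then
\begin{equation}
\dist(x^m,W_m)=\dist((x\otimes x')^m,U)\leq\delta'+2m\delta'=\delta.
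\end{equation}
By soundness, $\|x-\varphi\|\leq\gamma$ for some $\varphi\in R$.
So $\|v-\varphi\otimes x'\|\leq2\delta'+\gamma\leq2\eps\sqrt a$, and
\begin{equation}
\sqrt{F_R(\rho)}\geq|\ip{\psi}{\varphi\otimes x'}|\geq(1-4\eps)\sqrt a.
\end{equation}
Squaring gives the lemma.
\end{proof}

The probability $\tr\Pi_t\rho^{\otimes t}$ can be exponentially small in $t$, so that
estimating it by repetition is expensive.
One joint measurement avoids this cost.%
\footnote{Taking a threshold in the spectrum of an average of projections is the device
behind the quantum OR bound of Harrow, Lin and Montanaro \cite{HLM}.
We use an operator monotone threshold.}

\begin{lemma}\label{L3}
Let $a,\eps\in(0,1]$ and $t\geq32/\eps$.
Suppose that $\tr\Pi_t\rho^{\otimes t}\leq((1-3\eps/4)a)^t$ for each state $\rho$ with
$F_R(\rho)\leq(1-\eps)a$.
Then $R$ has a complete test on $N:=\lceil8t/(\eps a)\rceil$ copies that accepts $\rho$ with
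probability at least $2/3$ if $F_R(\rho)\geq a$, and at most $1/3$ if
$F_R(\rho)\leq(1-\eps)a$.
\end{lemma}

\begin{proof}
Let $A$ be the average, over all sets of $t$ of the $N$ factors, of $\Pi_t$ acting on
those factors.
Define $\theta:=((1-\eps/2)a)^t$ and
\begin{equation}
M:=(1+\theta)A(A+\theta I)^{-1}.
\end{equation}
As $0\leq A\leq I$, the operator $M$ is a test.
It is complete, since $A\varphi^N=\varphi^N$ for each $\varphi\in R$.

If $F_R(\rho)\leq(1-\eps)a$, then $M\leq2A/\theta$ gives
\begin{equation}
\tr M\rho^{\otimes N}\leq2\theta^{-1}\tr\Pi_t\rho^{\otimes t}\leq2e^{-\eps t/4}<1/3.
\end{equation}

Next let $\varphi\in R$ satisfy $p:=\ip{\varphi}{\rho\varphi}\geq a$.
Let $X$ be the sum, over the $N$ factors, of the projection onto $\varphi$.
In the state $\rho^{\otimes N}$, the observable $X$ is binomially distributed with
parameters $N$ and $p$.
Since $\Pi_t$ dominates the projection onto $\varphi^t$, we have
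$A\geq A_\varphi:=\binom{X}{t}/\binom{N}{t}$.
Inversion reverses the order of positive definite operators, so
\begin{equation}
I-M\leq\theta(A+\theta I)^{-1}\leq\theta(A_\varphi+\theta I)^{-1}.
\end{equation}
The right side is a function of $X$ with values in $[0,1]$.
By Chernoff's bound, $X<(1-\eps/8)aN$ has probability at most
$e^{-\eps^2aN/128}\leq e^{-2}$.
For all other values of $X$ we have $X-t\geq(1-\eps/4)aN$, and so
\begin{equation}
A_\varphi\geq((X-t)/N)^t\geq((1-\eps/4)a)^t\geq e^{\eps t/4}\theta.
\end{equation}
Therefore $M$ rejects $\rho$ with probability at most $e^{-2}+e^{-8}<1/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(i)$\Rightarrow$(ii):
Write $a:=(\tr\Pi_t\rho^{\otimes t})^{1/t}$.
As $\Pi_t$ dominates the projection onto $\varphi^t$ for each $\varphi\in R$, we have
$a\geq F_R(\rho)$.
Let $0<\eps\leq1/8$ and $\gamma:=\eps^{3/2}$.
By (i) there are $m\geq2$ and $0<\delta\leq\gamma$ such that all $R\in\mathcal R$ are
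$(m,\gamma,\delta)$-sound.
Let $t$ satisfy (\ref{tbound2}) with $\eps$ in the place of $a$.
If $a\leq\eps$, then $a-F_R(\rho)\leq\eps$.
If $a>\eps$, then Lemma \ref{L2} applies, and $a-F_R(\rho)\leq8\eps$.

\medskip\noindent
(ii)$\Rightarrow$(iii):
Let $\eps:=1-a'/a$.
Choose $t\geq32/\eps$ such that
$(\tr\Pi_t\rho^{\otimes t})^{1/t}\leq F_R(\rho)+\eps a/4$ for all $R\in\mathcal R$ and
all $\rho$, and apply Lemma \ref{L3}.

\medskip\noindent
(iii)$\Rightarrow$(i):
We may assume $\gamma\leq1$.
Take $a:=1$ and $a':=1-\gamma^2/2$, and use (\ref{distF}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $a_1:=(1-3\eps/4)a$ and $\eps_1:=\eps/32$.
Then $a_1\geq a/4$, so $\gamma\leq\eps_1\sqrt{a_1}$.
Let $t$ be the least integer satisfying (\ref{tbound2}) for $a_1$ and $\eps_1$.
Then $t\geq32/\eps$ and $t=O(m^2(16/a)^{m+1}\ln(2/a)(\eps\delta)^{-2})$.
By Lemma \ref{L2}, $\tr\Pi_t\rho^{\otimes t}\geq a_1^t$ implies
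$F_R(\rho)\geq(1-\eps/4)a_1>(1-\eps)a$.
So Lemma \ref{L3} applies.
\end{proof}

\section{Applications}

Call a class $R$ \emph{$(m,C)$-rigid}, where $m\geq2$ and $C\geq1$, if
$\dist(v,R)\leq C\dist(v^m,W_m)$ for each unit vector $v$.
By (\ref{distF}) and (\ref{rej}), this holds with $C=\sqrt{2/c}$ if, for some $0<c\leq1$,
a complete $m$-copy test rejects each unit vector $v$ with probability at least
$c(1-F_R(v))$.

Fix $m$ and $C$, and let $0<\Delta\leq a\leq1$.
Theorem \ref{T2}, with $\eps:=\Delta/a$ and $\delta:=\gamma/C$, shows that for each
$(m,C)$-rigid class $R$,
\begin{equation}\label{rigid}
O\bigl(a^{2-m}\Delta^{-5}\ln(2/a)\bigr)
\end{equation}
copies distinguish $F_R(\rho)\geq a$ from $F_R(\rho)\leq a-\Delta$.
Here and below the error probability is at most $1/3$.
Binary search over $a$, with majority votes, then estimates $F_R(\rho)$ within $\Delta$
from $\widetilde O(\Delta^{-m-3})$ copies, where $\widetilde O$ hides powers of
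$\ln(2/\Delta)$.

The comparisons below are with the results known to us, and they concern only the number of
copies.
Several of the earlier algorithms are also efficient in time, which we do not claim for ours.

\medskip
\noindent
{\bf 1. Stabilizer states.}
Let $R$ be the class of stabilizer states on $n$ qubits.
Grewal, Iyer, Kretschmer and Liang \cite{GIKL} gave a tolerant test for a restricted range
of thresholds.
Arunachalam and Dutt \cite{AD}, Bao, van Dordrecht and Helsen \cite{BDH}, and Mehraban and
Tahmasbi \cite{MT} distinguish $F_R(\rho)\geq a$ from $F_R(\rho)\leq ca^K$, for pure $\rho$ and
absolute constants $c$ and $K>1$.
Their proofs rest on the polynomial Freiman--Ruzsa theorem \cite{GGMT}.
Chen, Gong, Ye and Zhang \cite{CGYZ} estimate $F_R(\rho)$ to any accuracy, with a number of
copies that grows with $n$.
The next theorem has neither a gap between the thresholds nor a dependence on $n$,
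and its proof uses no additive combinatorics.

\begin{theorem}
For each $n$ and each state $\rho$ on $n$ qubits,
$O(a^{-4}\Delta^{-5}\ln(2/a))$ copies distinguish stabilizer fidelity at least $a$ from
stabilizer fidelity at most $a-\Delta$.
The stabilizer fidelity can be estimated within $\Delta$ from $\widetilde O(\Delta^{-9})$
copies.
\end{theorem}

\begin{proof}
Gross, Nezami and Walter \cite{GNW} give a complete 6-copy test that rejects each unit
vector $v$ with probability at least $(1-F_R(v))/4$.
So (\ref{rigid}) holds with $m=6$.
\end{proof}

\medskip
\noindent
{\bf 2. Product states.}
Let $H=H_1\otimes\cdots\otimes H_n$, and let $R$ be the class of unit vectors
$x_1\otimes\cdots\otimes x_n$.
For pure $\rho$, the number $F_R(\rho)$ is the squared injective norm of a tensor, and it
determines the geometric measure of entanglement.
The acceptance probability of the product test of Harrow and Montanaro \cite{HM}
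(see also \cite{SW}) determines $1-F_R(\rho)$ only up to a constant factor.
Bakshi et al.\ \cite{BBK} find a nearly closest product state, from a number of copies that
grows with $n$.

\begin{theorem}
For all $n$ and $H_1,\ldots,H_n$, and each state $\rho$ on $H_1\otimes\cdots\otimes H_n$,
the largest fidelity of $\rho$ with a pure product state can be estimated within $\Delta$
from $\widetilde O(\Delta^{-5})$ copies.
\end{theorem}

\begin{proof}
The product test is a complete 2-copy test.
By \cite{HM}, it rejects each unit vector $v$ with probability at least $c(1-F_R(v))$, for an
absolute constant $c>0$.
So (\ref{rigid}) holds with $m=2$.
\end{proof}

\medskip
\noindent
{\bf 3. Short superpositions.}
The approximating vectors in \cite{Sch} are combinations of $k$ members of $R$ with bounded
coefficients.
The fidelity with such vectors can be handled as well.
Let $F_k(\rho)$ be the supremum of $\ip{s}{\rho s}$ over all unit vectors
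$s=\sum_{i=1}^kc_i\varphi_i$ with $\varphi_1,\ldots,\varphi_k\in R$.
For $L\geq1$, let $F_{k,L}(\rho)$ be the same supremum under the condition
$\sum_i|c_i|^2\leq L$.

\begin{theorem}\label{T5}
Let $R$ be $(m,C)$-rigid.
Then $(2kL/\Delta)^{O(1)}$ copies distinguish $F_{k,L}(\rho)\geq a$ from
$F_k(\rho)\leq a-\Delta$.
The exponent depends only on $m$ and $C$.
\end{theorem}

\begin{proof}
Let $K:=\{c\varphi\mid c\in\C,\ \varphi\in R\}$.
For nonzero $x\in H$, rigidity gives $\dist(x,K)\leq C\|x\|^{1-m}\dist(x^m,W_m)$.
As also $\dist(x,K)\leq\|x\|$, we have
\begin{equation}\label{cone}
\dist(x,K)^m\leq C\dist(x^m,W_m)\quad\text{for all }x\in H.
\end{equation}
Put $\eta:=\Delta/(2L)$.
Let $R'$ be the class of those unit vectors in the direct sum of $k+1$ copies of $H$ that have
the form
\begin{equation}\label{form}
\bigl(\eta^{-1/2}(y_1+\cdots+y_k),\,y_1,\ldots,y_k\bigr),\qquad y_1,\ldots,y_k\in K.
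\end{equation}
Regard $\rho$ as a state on the first summand.
Then $F_{R'}(\rho)$ is the supremum of
$\ip{s}{\rho s}/(\|s\|^2+\eta\sum_i\|y_i\|^2)$, where $s=\sum_iy_i$ and the $y_i\in K$ are
not all zero.
Hence
\begin{equation}\label{sandwich}
F_{k,L}(\rho)-\Delta/2\leq\frac{F_{k,L}(\rho)}{1+\eta L}\leq F_{R'}(\rho)\leq F_k(\rho).
\end{equation}

Let $0<\gamma\leq1$, $\sigma:=\gamma\sqrt\eta/(8k)$, and $\delta:=\sigma^m/C$.
We claim that $R'$ is $(m,\gamma,\delta)$-sound.
Let $v=(v_0,\ldots,v_k)$ be a unit vector with $\dist(v^m,W_m(R'))\leq\delta$.
For $i\geq1$, the projection onto the summand with index $i$ maps $R'$ into $K$.
So its $m$-th tensor power maps $W_m(R')$ into $W_m(R)$, and
$\dist(v_i^m,W_m(R))\leq\delta$.
By (\ref{cone}), there is a $y_i\in K$ with $\|v_i-y_i\|\leq\sigma$.

The linear map $q(v):=v_0-\eta^{-1/2}(v_1+\cdots+v_k)$ vanishes on $R'$, so $q^{\otimes m}$
vanishes on $W_m(R')$.
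Hence $\|q(v)\|\leq\|q\|\delta^{1/m}\leq2k\eta^{-1/2}\sigma$.
The vector $y$ in (\ref{form}) therefore satisfies
\begin{equation}
\|v-y\|\leq\|q(v)\|+(\eta^{-1/2}+1)k\sigma\leq4k\eta^{-1/2}\sigma=\gamma/2.
\end{equation}
So $y\neq0$, and $y/\|y\|\in R'$ is within distance $\gamma$ of $v$.
This proves the claim.

By (\ref{sandwich}), it suffices to distinguish $F_{R'}(\rho)\geq a-\Delta/2$ from
$F_{R'}(\rho)\leq a-\Delta$.
Theorem \ref{T2} does this within the stated number of copies.
\end{proof}

For product states, Theorem \ref{T5} is a tolerant test for tensor rank at most $k$ with
bounded coefficients, independent of the number of parties and of their dimensions.
For stabilizer states the bound on the coefficients is automatic, by a lattice argument
due to Kalra and Sinha \cite{KS}, which we include.

\begin{theorem}
For each $n$ and each state $\rho$ on $n$ qubits, the largest fidelity of $\rho$ with a pure
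state of stabilizer rank at most $k$ can be estimated within $\Delta$ from
$(2k^k/\Delta)^{O(1)}$ copies.
\end{theorem}

\begin{proof}
With suitable phases, the stabilizer states on $n$ qubits are minimal vectors of a scaled
Barnes--Wall lattice over $\Z[i]$ (see \cite{KlS}).
So each nonzero $\Z[i]$-linear combination of them has norm at least 1.

Let $\varphi_1,\ldots,\varphi_j$ be linearly independent stabilizer states with these phases,
where $j\leq k$, and let $G$ be their Gram matrix.
They generate a real lattice of rank $2j$ and covolume $\det G$.
The open balls of radius $1/2$ around its points are disjoint, so
$\det G\geq(\pi/4)^j/j!$.
As $\tr G=j$, any $j-1$ eigenvalues of $G$ have product at most $e$.
So the least eigenvalue of $G$ is at least $1/L$, where $L:=e(4/\pi)^kk!$.

Each vector of stabilizer rank at most $k$ is a combination of at most $k$ independent
stabilizer states.
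Hence $F_k=F_{k,L}$, and Theorem \ref{T5} with binary search gives the result.
\end{proof}

We have not determined the best exponents.
Already for a class consisting of one state, order $\Delta^{-2}$ copies are necessary.
Nor do we know whether the exponential dependence on $m$ in Theorem \ref{T2} is needed.

\end{document}
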